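\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cf}{cf}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\begin{document}
\title{Diamonds above a strongly compact cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that above a strongly compact cardinal Jensen's diamond is a statement of cardinal arithmetic: for regular \(\kappa\), the principle \(\diamondsuit_\kappa\) holds if and only if \(\kappa^{<\kappa}=\kappa\). In particular, it holds at every inaccessible cardinal, and so at every weakly compact cardinal, above a strongly compact one. Under Martin's maximum the same equivalence holds at all uncountable regular cardinals. Above a supercompact cardinal \(\delta\) the diamonds can be read off from a single Laver function for \(\delta\), and they guess \(2^\kappa\) many targets jointly.
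\end{abstract}

\maketitle

\section{Introduction}

Laver~\cite{Laver} showed that every supercompact cardinal \(\delta\) carries a function \(\ell\colon\delta\to V_\delta\) with the following property: for all \(\theta\geq\delta\) and \(a\in H_{\theta^+}\), some \(\theta\)-supercompactness embedding \(j\) with critical point \(\delta\) satisfies \(j(\ell)(\delta)=a\). Habič~\cite{Habic} develops the analogy between such functions and diamond sequences. He shows, among other things, that \(\diamondsuit_\kappa\)-sequences are exactly the Laver functions for generic embeddings with critical point \(\kappa\). In that picture the guessing happens at the critical point. We shall instead guess at \(\sup j[\kappa]\), for an embedding whose critical point lies below \(\kappa\). This turns out to bear on the basic question of which cardinals carry a diamond sequence at all.

The obvious necessary condition for \(\diamondsuit_\kappa\) is \(\kappa^{<\kappa}=\kappa\). By Shelah's theorem~\cite{Shelah} it is sufficient when \(\kappa\) is a successor cardinal above \(\omega_1\). At limit cardinals it is not sufficient: Woodin used Radin forcing to make \(\diamondsuit_\kappa\) fail at an inaccessible \(\kappa\) (see~\cite{BenNeria}). Golshani~\cite{Golshani} obtained the failure at the least inaccessible, and Ben-Neria~\cite{BenNeria} and Ben-Neria and Zhang~\cite{BNZ} combined it with strong forms of stationary reflection. The restriction of diamond to the regular cardinals can fail at indescribable and at strongly unfoldable cardinals~\cite{Hauser,DH}.

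The main positive results at inaccessible cardinals have been of two kinds. Either \(\kappa\) is itself very large, as in the theorem of Jensen and Kunen~\cite{JK} that diamond holds at subtle cardinals, or the universe is close to a core model, as in the work of Jensen and Zeman~\cite{Zeman}. It has long been asked whether weak compactness of \(\kappa\) is enough (see~\cite{RinotSurvey,BNZ}). We find a condition of a third kind, which asks nothing further of \(\kappa\).

\begin{theorem}\label{thm:main}
Let \(\delta\) be strongly compact, or just \(\omega_1\)-strongly compact, and let \(\kappa>\delta\) be regular. Then \(\diamondsuit_\kappa\) holds if and only if \(\kappa^{<\kappa}=\kappa\).
\end{theorem}

\begin{theorem}\label{thm:MM}
Assume Martin's maximum and let \(\kappa\) be any uncountable regular cardinal. Then \(\diamondsuit_\kappa\) holds if and only if \(\kappa^{<\kappa}=\kappa\).
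\end{theorem}

Thus the failure of diamond at an inaccessible behaves like the failure of the singular cardinals hypothesis. It can be forced, but it cannot occur above a strongly compact cardinal or under Martin's maximum; compare~\cite{Solovay} and~\cite{FMS}. In particular, the question about weakly compact cardinals has a positive answer in both settings. We do not decide what happens at weakly compact cardinals in ZFC alone.

The proofs are short and their ingredients are known. Coding a small set by the stationary sets that reflect at its supremum is Solovay's idea~\cite{Solovay}; see also Ketonen~\cite{Ketonen}. The passage from small approximations to exact guesses is Shelah's argument from~\cite{Shelah}. The closest earlier work that we know of is Rinot's~\cite{Rinot}, where diamonds at successors of singular cardinals are derived from stationary families of small sets on which the supremum function has small fibres. What we add is that reflection supplies the small sets at \emph{limit} cardinals, where the sets in Shelah's proof are not available.

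Section~\ref{sec:example} treats the supercompact case, where the diamond sequence can be written down explicitly. Section~\ref{sec:hitting} isolates the property of this construction that matters. Theorems~\ref{thm:main} and~\ref{thm:MM} are proved in Sections~\ref{sec:compact} and~\ref{sec:MM}. Section~\ref{sec:joint} returns to joint diamonds and answers the last question of~\cite{Habic}. Open problems are stated next to the results that suggest them.

\section{Stepping up a Laver function: a motivating example}
\label{sec:example}

Throughout, \(\kappa\) is an uncountable regular cardinal. We write \(E^\kappa_\nu\) and \(E^\kappa_{\leq\nu}\) for the sets of limit ordinals below \(\kappa\) of cofinality \(\nu\) and of cofinality at most \(\nu\). For \(T\subseteq\kappa\), the principle \(\diamondsuit(T)\) asserts that there are sets \(d(\alpha)\subseteq\alpha\) such that, for every \(X\subseteq\kappa\), stationarily many \(\alpha\in T\) satisfy \(d(\alpha)=X\cap\alpha\). It implies \(\diamondsuit_\kappa\), which is \(\diamondsuit(\kappa)\).

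Fix a partition \(\langle S_i;i<\kappa\rangle\) of \(E^\kappa_\omega\) into stationary sets. For \(\alpha<\kappa\) of uncountable cofinality let
\[
r(\alpha)=\{i<\alpha;\ S_i\cap\alpha\text{ is stationary in }\alpha\},
\]
and put \(r(\alpha)=\emptyset\) for all other \(\alpha\). A club in \(\alpha\) of order type \(\cf(\alpha)\) meets each of the pairwise disjoint sets \(S_i\) with \(i\in r(\alpha)\). Hence
\[
|r(\alpha)|\leq\cf(\alpha).
\]
The next lemma, essentially due to Solovay, shows that these small sets can nevertheless cover a great deal.

\begin{lemma}\label{lem:solovay}
Let \(\lambda\) be uncountable and regular, and let \(S\subseteq E^\lambda_\omega\) be stationary. Let \(j\colon V\to M\) be an elementary embedding into a transitive class, defined in \(V\) or in a proper forcing extension of \(V\), and let \(\rho=\sup j[\lambda]\). Then, in \(M\), the ordinal \(\rho\) has uncountable cofinality and \(j(S)\cap\rho\) is stationary in \(\rho\).
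\end{lemma}

\begin{proof}
Work in the model where \(j\) is defined. By properness, \(\lambda\) has uncountable cofinality and \(S\) is stationary there. So \(\rho\) also has uncountable cofinality.

Let \(D\in M\) be club in \(\rho\). The set of those \(\beta<\lambda\) for which \(\sup j[\beta]\) is a limit point of \(D\) is club in \(\lambda\), so it contains some \(\beta\in S\). As \(\beta\) has cofinality \(\omega\) in \(V\), we have \(j(\beta)=\sup j[\beta]\). Therefore \(j(\beta)\in D\cap j(S)\).
\end{proof}

Following~\cite{Habic}, we think of a family of guessing sequences as \emph{joint} if one embedding makes all of them guess their respective targets. A single Laver function produces such families at all suitable cardinals above it.

\begin{proposition}\label{prop:stepup}
Let \(\delta\) be supercompact and let \(\kappa>\delta\) satisfy \(\kappa^{<\kappa}=\kappa\). There are functions \(d_s\) on \(\kappa\), for \(s\subseteq\kappa\), with the following property. For any sequence \(\langle a_s;s\subseteq\kappa\rangle\) of subsets of \(\kappa\) there is a \(2^\kappa\)-supercompactness embedding \(j\) with critical point \(\delta\) such that, for \(\rho=\sup j[\kappa]\),
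\[
j(d_s)(\rho)=j(a_s)\cap\rho\qquad\text{for all }s\subseteq\kappa.
\]
In particular, each \(d_s\) is a \(\diamondsuit_\kappa\)-sequence.
\end{proposition}

\begin{proof}
Let \(\ell\) be a Laver function for \(\delta\) and let \(\langle b_i;i<\kappa\rangle\) list the bounded subsets of \(\kappa\). Write \(\pi_\alpha\) for the transitive collapse map of \(r(\alpha)\). Suppose that \(r(\alpha)\cap\delta\) is an ordinal below \(\delta\) and that \(f=\ell(r(\alpha)\cap\delta)\) is a function defined at \(\pi_\alpha[s\cap r(\alpha)]\). In this case let
\[
d_s(\alpha)=\alpha\cap\bigcup\bigl\{b_i;\ i\in r(\alpha)\text{ and }\pi_\alpha(i)\in f\bigl(\pi_\alpha[s\cap r(\alpha)]\bigr)\bigr\}.
\]
Otherwise let \(d_s(\alpha)=\emptyset\).

Given the targets, let \(Y_s\) be the set of all \(i\) such that \(b_i=a_s\cap\gamma\) for some \(\gamma<\kappa\). Choose \(j\colon V\to M\) so that \(j(\ell)(\delta)\) is the function \(s\mapsto Y_s\). Since \(j[\kappa]\in M\), the ordinal \(\rho\) has cofinality \(\kappa\) in \(M\), and so \(\rho<j(\kappa)\).

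We claim that \(j(r)(\rho)=j[\kappa]\). The inclusion from right to left is Lemma~\ref{lem:solovay}. Conversely, if \(i\in j(r)(\rho)\), then the \(i\)th cell of the image of our partition contains a limit point of \(j[\kappa]\). This point has cofinality \(\omega\), so it is \(j(\beta)\) for some \(\beta\in E^\kappa_\omega\). If \(\beta\in S_{i'}\), then \(i=j(i')\).

It follows that \(j(r)(\rho)\cap j(\delta)=\delta\). The collapse map of \(j(r)(\rho)\) is \(j^{-1}\), and it takes \(j(s)\cap j[\kappa]\) to \(s\). Therefore
\[
j(d_s)(\rho)=\rho\cap\bigcup_{i\in Y_s}j(b_i)=\bigcup_{\gamma<\kappa}j(a_s\cap\gamma)=j(a_s)\cap\rho.
\]
Finally, \(\rho\in j(C)\) for every club \(C\subseteq\kappa\), so by elementarity \(d_s\) guesses \(a_s\) at some point of \(C\).
\end{proof}

\section{Diamonds from reflection}
\label{sec:hitting}

The argument just given used a Laver function, and it used that \(j[\kappa]\) is an element of \(M\). Neither is provided by the hypotheses of our main theorems. Fortunately, it is enough for \(r(\alpha)\) to contain cofinally many codes for initial segments of the target. We need not know which elements of \(r(\alpha)\) they are.

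\begin{definition}
Let \(T\subseteq\kappa\) be a set of limit ordinals and let \(\nu\) be an infinite cardinal. A \emph{\(\nu\)-hitting sequence on \(T\)} is a sequence \(\langle y_\alpha;\alpha\in T\rangle\), with \(y_\alpha\subseteq\alpha\) and \(|y_\alpha|\leq\nu\), such that for every unbounded \(Y\subseteq\kappa\) there is an \(\alpha\in T\) for which \(Y\cap y_\alpha\) is unbounded in \(\alpha\).
\end{definition}

The following theorem is proved by the method of~\cite{Shelah}. We give the details because \(\kappa\) need not be a successor here.

\begin{theorem}\label{thm:hitting}
Suppose that \(\kappa^{<\kappa}=\kappa\), that \(\nu^+<\kappa\), and that there is a \(\nu\)-hitting sequence on \(T\). Then \(\diamondsuit(T)\) holds.
\end{theorem}

\begin{proof}
Let \(\langle y_\alpha;\alpha\in T\rangle\) be the hitting sequence. Let \(\langle(\gamma_i,Z_i);i<\kappa\rangle\) list all pairs \((\gamma,Z)\) with \(\gamma<\kappa\) and \(Z\subseteq\nu^+\times\gamma\), each pair appearing \(\kappa\) many times. For \(\xi<\nu^+\) write \(Z_i^\xi=\{\beta;(\xi,\beta)\in Z_i\}\).

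Assume that \(\diamondsuit(T)\) fails. We choose sets \(X_\xi\subseteq\kappa\) and clubs \(C_\xi\subseteq\kappa\) by recursion on \(\xi<\nu^+\). At stage \(\xi\), for \(\alpha\in T\), let
\begin{align*}
y_\alpha^\xi&=\{i\in y_\alpha;\ \gamma_i\leq\alpha\text{ and }Z_i^\eta=X_\eta\cap\gamma_i\text{ for all }\eta<\xi\},\\
d^\xi(\alpha)&=\bigcup\{Z_i^\xi;\ i\in y_\alpha^\xi\}.
\end{align*}
Since \(d^\xi\) does not witness \(\diamondsuit(T)\), we can pick \(X_\xi\) and \(C_\xi\) so that
\begin{equation}\label{eq:fail}
d^\xi(\alpha)\neq X_\xi\cap\alpha\qquad\text{for all }\alpha\in C_\xi\cap T.
\end{equation}

Let \(Z=\bigcup_{\xi<\nu^+}\{\xi\}\times X_\xi\), and let \(C=\bigcap_{\xi<\nu^+}C_\xi\), which is club because \(\nu^+<\kappa\). We now choose an increasing sequence \(\langle i_\varepsilon;\varepsilon<\kappa\rangle\). At step \(\varepsilon\), take some \(\gamma\in C\) above all the indices chosen so far, and let \(i_\varepsilon\geq\gamma\) be an index of the pair \((\gamma,Z\cap(\nu^+\times\gamma))\). Put \(Y=\{i_\varepsilon;\varepsilon<\kappa\}\), and fix \(\alpha\in T\) such that \(Y\cap y_\alpha\) is unbounded in \(\alpha\).

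Whenever \(i<i'\) are in \(Y\), we have \(\gamma_i\leq i<\gamma_{i'}\). So the ordinals \(\gamma_i\) for \(i\in Y\cap y_\alpha\) are cofinal in \(\alpha\), and hence \(\alpha\in C\). Moreover, each \(i\in Y\) satisfies \(Z_i^\xi=X_\xi\cap\gamma_i\) for all \(\xi\). It follows that, for every \(\xi<\nu^+\),
\[
Y\cap y_\alpha\subseteq y_\alpha^\xi\qquad\text{and}\qquad X_\xi\cap\alpha\subseteq d^\xi(\alpha).
\]

The sets \(y_\alpha^\xi\), for \(\xi<\nu^+\), form a decreasing sequence of subsets of a set of size at most \(\nu\). There is therefore a \(\xi\) with \(y_\alpha^{\xi+1}=y_\alpha^\xi\). For this \(\xi\), every \(i\in y_\alpha^\xi\) satisfies \(Z_i^\xi=X_\xi\cap\gamma_i\), which gives \(d^\xi(\alpha)\subseteq X_\xi\cap\alpha\). Thus \(d^\xi(\alpha)=X_\xi\cap\alpha\), contradicting~\eqref{eq:fail}.
\end{proof}

Applying the theorem with \(y_\alpha=r(\alpha)\), we see that a form of diagonal stationary reflection implies diamond.

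\begin{corollary}\label{cor:reflection}
Suppose that \(\kappa^{<\kappa}=\kappa\), that \(\nu^+<\kappa\), and that \(T\subseteq E^\kappa_{\leq\nu}\). Assume that for every unbounded \(Y\subseteq\kappa\) there is an \(\alpha\in T\) such that \(Y\cap r(\alpha)\) is unbounded in \(\alpha\). Then \(\diamondsuit(T)\) holds.
\end{corollary}

Reflection principles of this sort have been studied by Larson~\cite{Larson}, Cox~\cite{Cox}, and Fuchs and Lambie-Hanson~\cite{FLH}. The bound on the cofinality of the reflection points is essential. Without it, diagonal stationary reflection at an inaccessible cardinal is consistent with the failure of diamond~\cite{BNZ}.

\section{Diamonds above a strongly compact cardinal}
\label{sec:compact}

We first state a local result. It allows generic embeddings, and so applies equally to small cardinals that are generically strongly compact by proper forcing.

\begin{theorem}\label{thm:embedding}
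Suppose that \(\kappa^{<\kappa}=\kappa\), that \(\nu^+<\kappa\), and that \(T\subseteq E^\kappa_{\leq\nu}\). Assume that, in \(V\) or in a proper forcing extension, there is an elementary embedding \(j\colon V\to M\) with \(M\) transitive and \(\sup j[\kappa]\in j(T)\). Then \(\diamondsuit(T)\) holds in \(V\).
\end{theorem}

\begin{proof}
Let \(\rho=\sup j[\kappa]\). By Lemma~\ref{lem:solovay} we have \(j[\kappa]\subseteq j(r)(\rho)\). If \(Y\subseteq\kappa\) is unbounded, then \(j(Y)\cap j(r)(\rho)\) contains \(j[Y]\) and is thus unbounded in \(\rho\). By elementarity there is an \(\alpha\in T\) such that \(Y\cap r(\alpha)\) is unbounded in \(\alpha\). Now apply Corollary~\ref{cor:reflection}.
\end{proof}

Recall from~\cite{BM} that an uncountable cardinal \(\delta\) is \emph{\(\omega_1\)-strongly compact} if every \(\delta\)-complete filter extends to a countably complete ultrafilter. Every strongly compact cardinal has this property.

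\begin{lemma}\label{lem:cover}
Let \(\lambda>\delta\) be regular, and suppose that there is a countably complete fine ultrafilter on \([\lambda]^{\leq\delta}\), with ultrapower embedding \(j\colon V\to M\). Then \(\sup j[\lambda]\in j(E^\lambda_{\leq\delta})\). Such an ultrafilter exists if \(\delta\) is \(\omega_1\)-strongly compact.
\end{lemma}

\begin{proof}
Let \(\rho=\sup j[\lambda]\). By fineness, the set represented by the identity function contains \(j[\lambda]\), and it has size at most \(j(\delta)\) in \(M\). Hence \(\cf^M(\rho)\leq j(\delta)\). Since \(j(\lambda)\) is regular in \(M\) and greater than \(j(\delta)\), it follows that \(\rho<j(\lambda)\).

For the last sentence, note that the sets \(\{x;z\subseteq x\}\), for \(z\in[\lambda]^{\leq\delta}\), generate a \(\delta^+\)-complete filter on \([\lambda]^{\leq\delta}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
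A \(\diamondsuit_\kappa\)-sequence lists every bounded subset of \(\kappa\), so \(\diamondsuit_\kappa\) implies \(\kappa^{<\kappa}=\kappa\). For the converse, assume \(\kappa^{<\kappa}=\kappa\). If \(\kappa>\delta^+\), then Lemma~\ref{lem:cover} and Theorem~\ref{thm:embedding} give \(\diamondsuit(E^\kappa_{\leq\delta})\). If \(\kappa=\delta^+\), we use Shelah's theorem~\cite{Shelah} that \(2^\mu=\mu^+\) implies \(\diamondsuit_{\mu^+}\) for every uncountable cardinal \(\mu\).
\end{proof}

When \(\delta\) is strongly compact and \(\kappa>\delta^+\), we may instead use a \(\delta\)-complete fine ultrafilter on \([\kappa]^{<\delta}\). Then \(j\) fixes every \(\mu<\delta\) and \(\kappa\leq\cf^M(\sup j[\kappa])<j(\delta)\). So, still assuming \(\kappa^{<\kappa}=\kappa\), diamond holds on \(\{\alpha<\kappa;\mu<\cf(\alpha)<\delta\}\) for every \(\mu<\delta\).

For a weakly compact \(\kappa\), the strong compactness is only needed below \(\kappa\).

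\begin{corollary}\label{cor:wc}
Suppose that \(\kappa\) is weakly compact and that \(V_\kappa\) satisfies ``\(\delta\) is \(\omega_1\)-strongly compact''. Then \(\diamondsuit(E^\kappa_{\leq\delta})\) holds.
\end{corollary}

\begin{proof}
Let \(Y\subseteq\kappa\) be unbounded. By \(\Pi^1_1\)-indescribability there is an inaccessible \(\lambda\) between \(\delta\) and \(\kappa\) such that \(Y\cap\lambda\) is unbounded in \(\lambda\) and \(S_i\cap\lambda\) is stationary in \(\lambda\) for all \(i<\lambda\). The ultrafilter on \([\lambda]^{\leq\delta}\) that Lemma~\ref{lem:cover} provides in \(V_\kappa\) is a countably complete fine ultrafilter in \(V\). Let \(j\) be its ultrapower embedding and let \(\rho=\sup j[\lambda]\). Then \(\rho\in j(E^\kappa_{\leq\delta})\).

Lemma~\ref{lem:solovay}, applied to the sets \(S_i\cap\lambda\), gives \(j[\lambda]\subseteq j(r)(\rho)\). So \(j(Y)\cap j(r)(\rho)\) is unbounded in \(\rho\). By elementarity the hypothesis of Corollary~\ref{cor:reflection} holds with \(T=E^\kappa_{\leq\delta}\).
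\end{proof}

Consequently, if diamond fails at a weakly compact \(\kappa\), then \(V_\kappa\) has no strongly compact cardinals. Our diamonds live on singular ordinals, so the theorem also says something new about very large \(\kappa\). For example, an extendible cardinal has a supercompact cardinal below it, and therefore satisfies diamond on a set of ordinals of bounded cofinality. Our method does not reach the least supercompact cardinal, nor does it let us prescribe the cofinality.

\begin{question}
Must the least supercompact cardinal \(\kappa\) satisfy diamond on the set of singular ordinals below \(\kappa\)?
\end{question}

\begin{question}
Does \(\diamondsuit(E^\kappa_\omega)\) hold for every inaccessible \(\kappa\) above a strongly compact cardinal?
\end{question}

\section{Diamonds from Martin's maximum}
\label{sec:MM}

Martin's maximum says that if a poset preserves stationary subsets of \(\omega_1\), then any \(\omega_1\) many of its dense subsets are met by a filter. We verify the hypothesis of Corollary~\ref{cor:reflection} using a diagonal version of the forcing with which Foreman, Magidor and Shelah~\cite{FMS} obtained simultaneous reflection. Arguments of this kind appear in~\cite{Larson,Cox}; we include one for completeness.

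\begin{lemma}\label{lem:MM}
Assume Martin's maximum. If \(\kappa\geq\omega_2\) is regular and \(Y\subseteq\kappa\) is unbounded, then there is an \(\alpha\in E^\kappa_{\omega_1}\) such that \(Y\cap r(\alpha)\) is unbounded in \(\alpha\).
\end{lemma}

\begin{proof}
Fix pairwise disjoint stationary sets \(A_\xi\) of countable limit ordinals, for \(\xi<\omega_1\), with \(\min A_\xi>\xi\). Let \(\PP\) consist of all increasing continuous functions \(p\colon\eta+1\to\kappa\), where \(\eta<\omega_1\), such that
\begin{enumerate}
\item \(p(\xi+1)\in Y\) for all \(\xi<\eta\), and
\item \(p(\zeta)\in S_{p(\xi+1)}\) whenever \(\zeta\leq\eta\) and \(\zeta\in A_\xi\).
\end{enumerate}
We call \(\eta\) the height of \(p\), and order \(\PP\) by end-extension. Fix a sufficiently large regular cardinal \(\chi\).

We first show the following, by induction on \(\eta<\omega_1\): if \(p\) has height less than \(\eta\) and \(\beta<\kappa\), then \(p\) has an extension \(q\) of height \(\eta\) with \(q(\eta)>\beta\). At a successor step we extend to the preceding height, if necessary, and append a large element of \(Y\).

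Let \(\eta\) be a limit ordinal. If \(\eta\in A_\xi\) for some \(\xi\), then \(\xi+1<\eta\), so by induction we may assume that \(p(\xi+1)\) is defined; put \(S=S_{p(\xi+1)}\). If there is no such \(\xi\), put \(S=E^\kappa_\omega\). Choose \(N\prec H_\chi\) containing \(\PP\), \(p\) and \(\beta\), with \(\omega_1\subseteq N\), such that \(\gamma=N\cap\kappa\) is an ordinal in \(S\). Take increasing sequences \(\langle\eta_n;n<\omega\rangle\) and \(\langle\gamma_n;n<\omega\rangle\), cofinal in \(\eta\) and \(\gamma\) respectively, with \(\eta_0\) above the height of \(p\). The induction hypothesis and elementarity give a descending sequence of conditions \(p_n\in N\) below \(p\), where \(p_n\) has height \(\eta_n\) and \(p_n(\eta_n)>\gamma_n\). Then \(q=\bigcup_np_n\cup\{(\eta,\gamma)\}\) is as required.

Next we show that \(\PP\) preserves stationary subsets of \(\omega_1\). Let \(A\subseteq\omega_1\) be stationary and let \(p\) be a condition. By Fodor's lemma we may shrink \(A\) so that it is either contained in a single \(A_\xi\) or disjoint from all of them. In the first case, extend \(p\) so that \(p(\xi+1)\) is defined and put \(S=S_{p(\xi+1)}\). In the second case put \(S=E^\kappa_\omega\).

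Let \(\dot C\) be any name, and choose \(N\prec H_\chi\) containing \(\PP\), \(p\) and \(\dot C\), with \(\omega_1\subseteq N\) and \(\gamma=N\cap\kappa\in S\). There is a countable \(N'\prec N\) which contains the same parameters, includes a cofinal subset of \(\gamma\), and has \(\zeta=N'\cap\omega_1\in A\). Take a descending sequence of conditions \(p_n\in N'\) below \(p\) which meets every dense set in \(N'\). By the previous step, the heights of the \(p_n\) converge to \(\zeta\) and their values converge to \(\gamma\). Hence \(q=\bigcup_np_n\cup\{(\zeta,\gamma)\}\) is a condition, and it lies in every dense open subset of \(\PP\) that belongs to \(N'\). If \(\dot C\) names an \(\omega\)-sequence of ordinals, then \(q\) decides it; so \(\omega_1\) is preserved. If \(\dot C\) names a club in \(\omega_1\), then \(q\) forces \(\zeta\in\dot C\); so \(A\) remains stationary.

Martin's maximum now gives a filter on \(\PP\) containing conditions of arbitrarily large height. Its union is an increasing continuous function \(c\colon\omega_1\to\kappa\). Let \(\alpha=\sup c[\omega_1]\), an element of \(E^\kappa_{\omega_1}\). For each \(\xi<\omega_1\), the set \(c[A_\xi]\) is stationary in \(\alpha\) and contained in \(S_{c(\xi+1)}\). Thus all the ordinals \(c(\xi+1)\) belong to \(Y\cap r(\alpha)\), and they are cofinal in \(\alpha\).
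\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MM}]
As before, we only need to derive \(\diamondsuit_\kappa\) from \(\kappa^{<\kappa}=\kappa\). The case \(\kappa=\omega_1\) does not arise, because Martin's maximum refutes the continuum hypothesis. The case \(\kappa=\omega_2\) is covered by Shelah's theorem. If \(\kappa>\omega_2\), then Lemma~\ref{lem:MM} and Corollary~\ref{cor:reflection}, with \(\nu=\omega_1\), give \(\diamondsuit(E^\kappa_{\omega_1})\).
\end{proof}

The proper forcing axiom is consistent with a nonreflecting stationary subset of \(E^\kappa_\omega\), so it cannot replace Martin's maximum in Lemma~\ref{lem:MM} for an arbitrary partition.

\begin{question}
Does the proper forcing axiom imply \(\diamondsuit_\kappa\) for every inaccessible \(\kappa\)?
\end{question}

\section{Joint diamonds}
\label{sec:joint}

We recall a definition from~\cite{Habic}. A sequence \(\langle d_\xi;\xi<2^\kappa\rangle\) of functions on \(\kappa\), with \(d_\xi(\alpha)\subseteq\alpha\), is a \emph{joint diamond sequence} if, for all targets \(a_\xi\subseteq\kappa\), some proper normal uniform filter on \(\kappa\) contains all of the sets \(\{\alpha;d_\xi(\alpha)=a_\xi\cap\alpha\}\). Habič proves that such a sequence exists if and only if \(\diamondsuit_\kappa\) holds. Together with Theorem~\ref{thm:main}, this recovers much of Proposition~\ref{prop:stepup} from strong compactness, with no Laver function assumed.

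\begin{corollary}
Let \(\delta\) be strongly compact and let \(\kappa>\delta\) satisfy \(\kappa^{<\kappa}=\kappa\). Then there is a joint diamond sequence \(\langle d_\xi;\xi<2^\kappa\rangle\). Moreover, for all targets \(a_\xi\subseteq\kappa\) there are an embedding \(j\colon V\to M\) with critical point at least \(\delta\) and an ordinal \(\rho\), lying in \(j(C)\) for every club \(C\subseteq\kappa\), such that \(j(d_\xi)(\rho)=j(a_\xi)\cap\rho\) for all \(\xi\).
\end{corollary}

\begin{proof}
The sequence exists by Theorem~\ref{thm:main} and Habič's theorem. A normal uniform filter on \(\kappa\) is \(\kappa\)-complete and contains the clubs. Extend the one associated with the targets to a \(\delta\)-complete ultrafilter, let \(j\) be the ultrapower embedding, and let \(\rho\) be the ordinal represented by the identity.
\end{proof}

A sequence \(\langle d_\xi;\xi<2^\kappa\rangle\) is \emph{treeable} if there are a bijection \(e\colon2^\kappa\to{}^\kappa2\) and a function \(D\) on \({}^{<\kappa}2\) such that, for each \(\xi\), we have \(d_\xi(\alpha)=D(e(\xi)\rest\alpha)\) for all sufficiently large \(\alpha<\kappa\). Habič asks whether it is consistent that every joint diamond sequence on \(\kappa\) of length \(2^\kappa\) is treeable. This can only happen vacuously.

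\begin{proposition}
If \(\diamondsuit_\kappa\) holds, then there is a joint diamond sequence of length \(2^\kappa\) which is not treeable.
\end{proposition}

\begin{proof}
Let \(D\) be a function from \({}^{<\kappa}2\) to the bounded subsets of \(\kappa\). Define \(\mathcal G_D\) to be the set of all \(g\subseteq\kappa\) for which some \(b\in{}^\kappa2\) satisfies \(D(b\rest(\alpha+1))=g\cap(\alpha+1)\) for all sufficiently large \(\alpha\). Since \(\kappa^{<\kappa}=\kappa\), there are only \(2^\kappa\) many such \(D\). We can therefore find a family \(\{g_\xi;\xi<2^\kappa\}\) of subsets of \(\kappa\) that differs from every \(\mathcal G_D\).

Take any joint diamond sequence of length \(2^\kappa\) and redefine it at successor ordinals by \(d_\xi(\alpha+1)=g_\xi\cap(\alpha+1)\). It remains joint, because normal uniform filters concentrate on limit ordinals. Suppose that \(e\) and \(D\) witness that it is treeable. We may assume that all values of \(D\) are bounded subsets of \(\kappa\). The branch \(e(\xi)\) puts \(g_\xi\), and no other set, into \(\mathcal G_D\). As \(e\) is onto, \(\mathcal G_D=\{g_\xi;\xi<2^\kappa\}\), a contradiction.
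\end{proof}

\end{document}
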